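\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{rk}[theorem]{Remark}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The strong Centre Conjecture in type $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $\Delta$ be a spherical building and let $\Sigma$ be a closed convex subset of $\Delta$, some point of which has no opposite in $\Sigma$.
The strong form of Tits' Centre Conjecture asserts that the automorphisms of $\Delta$ preserving $\Sigma$ have a common fixed point in $\Sigma$.
This is known for subcomplexes of thick buildings, and was proved by Balser and Lytchak for arbitrary $\Sigma$ of dimension at most two.

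We prove it in dimension at most six, and in any dimension if the irreducible factors of $\Delta$ have rank at most seven.
This settles the conjecture in type $E_7$, and reduces it in the exceptional types to subsets of $E_8$ buildings with non-empty interior.
We attach a Weyl group to $\Sigma$, and apply Morse theory to the polyhedron polar to the shortest unopposed lattice vectors in the cone over $\Sigma$.
\end{abstract}

\section{Introduction}

Let $\Delta$ be a spherical building, not necessarily thick, with its standard CAT(1) metric.
Two points of $\Delta$ are {\it opposite} if their distance is $\pi$.
A subset $\Sigma$ is {\it convex} if it contains the geodesic between any two of its points which are not opposite.
It is {\it completely reducible} if in addition each point of $\Sigma$ has an opposite in $\Sigma$.
The following is the strong Centre Conjecture (see \cite[\S 2]{bmr} and \cite[\S 1]{bl}).

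\begin{conjecture}\label{conj}
Let $\Sigma$ be a closed convex subset of $\Delta$ which is not completely reducible.
Then the stabilizer of $\Sigma$ in ${\rm Aut}\,\Delta$ fixes a point of $\Sigma$.
\end{conjecture}

The conjecture originates with Tits.
It entered geometric invariant theory through Mumford's question on optimal destabilizing cocharacters \cite[Ch. 2]{mum}, which was answered by Kempf \cite{kempf} and Rousseau \cite{rousseau}.
For {\it subcomplexes} of thick buildings it was proved by M\"uhlherr and Tits \cite{mt} in the classical types, by Leeb and Ramos-Cuevas \cite{lrc} in types $F_4$ and $E_6$, and by Ramos-Cuevas \cite{rc} in types $E_7$ and $E_8$.
M\"uhlherr and Weiss \cite{mw} gave another proof for chamber subcomplexes.

The convex sets of invariant theory are usually not subcomplexes, and for general $\Sigma$ much less is known.
Bate, Martin and R\"ohrle \cite{bmr} obtained several special cases by extending Kempf's method.
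The closest earlier results that we know of are those of Balser and Lytchak \cite{bl}, who found a fixed point (for all isometries of $\Sigma$) when $\Sigma$ has radius at most $\pi/2$ or dimension at most 2.
Our main result is:

\begin{theorem}\label{main}
Conjecture \ref{conj} holds if $\dim\Sigma\leq 6$.
It holds for all $\Sigma$ if each irreducible factor of $\Delta$ has rank at most $7$.
\end{theorem}

\begin{corollary}
Conjecture \ref{conj} holds for buildings of type $G_2$, $F_4$, $E_6$ and $E_7$.
In type $E_8$ it holds for every $\Sigma$ with empty interior.
\end{corollary}

We do not prove the conjecture in full: subsets of dimension at least 7 in type $E_8$, and in the classical types of rank at least 8, are not covered.

We work with the cone $X$ over $\Sigma$, in which two vectors have a sum and an inner product.
Let $U$ be the set of vectors with no opposite in $X$, and suppose that the stabilizer $\Gamma$ of $X$ fixes no non-zero vector of $X$.
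In Sect. \ref{sec:weyl} we construct a finite reflection group $W$ acting on a space $L$ of the same dimension as $X$.
Each point of $X$ then has a {\it type} in the fundamental chamber of $W$.
Since $X$ need not be a subcomplex, there is no evident reason for it to contain any vertices.
The first step, which occupies Sect. \ref{sec:bal} and Sect. \ref{sec:crit}, is to show:

{\it - In a counterexample of least dimension, $X$ contains a whole face of a Weyl chamber of $W$, of dimension at least $5$.}

The proof uses the norm as a Morse function on the polyhedron polar to a $\Gamma$-stable subset $F$ of $U$.
In the absence of critical points of index at least 2, a fixed point can be found from actions of $\Gamma$ on trees.
The second step (Sect. \ref{sec:root}) restricts the vertices which can occur:

{\it - If $W$ is irreducible of rank at least $5$, then no point of $U$ has the type of a root.}

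A similar statement holds for certain minuscule weights.
This leaves only faces of dimension 5 in Weyl groups of rank 7, which may avoid all of these vertices.
For such a face the Morse theory also supplies a relation between three points of $F$.
In Sect. \ref{sec:proof} we take $F$ to be the set of shortest lattice vectors in $U$, and show that this relation is impossible.

{\it Notation.}
The open ball with centre $x$ and radius $r$ is denoted $B(x,r)$.
Homology is singular homology with integer coefficients.
Simple roots $\alpha_i$ and fundamental weights $\omega_i$ are numbered as in \cite{bourbaki}, and we identify $\alpha_i$ with the node $i$ of the Dynkin diagram.

\section{Preliminaries}

\subsection{Vector buildings}

Let $V$ be the Euclidean cone over $\Delta$, a complete CAT(0) space with metric $d$ and origin $0$.
Its apartments are Euclidean vector spaces.
They are identified with a model $E$, uniquely up to the Weyl group $W_0$ of $\Delta$.
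Chambers are taken to be closed.
The {\it shape} of a point of $V$ is the $W_0$-orbit of its image in $E$.
An orbit of ${\rm Aut}\,\Delta$ has finitely many shapes.

Set $|x|=d(0,x)$, define $\ip xy$ by $d(x,y)^2=|x|^2+|y|^2-2\ip xy$, and let $x+y$ be twice the midpoint of $x$ and $y$.
These are the usual operations in any apartment containing $x$ and $y$.
Addition is commutative but not associative.
We use the following standard facts (see \cite{bh,kl}):

{\it - Any two chambers lie in an apartment.
If $y$ is sufficiently close to $z$, then every chamber containing $y$ contains $z$.

- The function $\ip a\cdot$ is linear on each chamber and $|a|$-Lipschitz.
It is concave, being a non-positive multiple of a Busemann function.
Thus $\ip a{x+y}\geq\ip ax+\ip ay$.

- Let $C$ be a chamber and $E_C$ the Euclidean space which it spans.
The retraction $\rho_C:V\rightarrow E_C$ is $1$-Lipschitz, and is a linear isometry on each apartment containing $C$.}

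It follows that $\rho=\rho_C$ preserves norms, and that
\begin{equation}\label{retr}
(\rho x,\rho y)\geq\ip xy,\quad\mbox{with equality if $x\in C$.}
\end{equation}
Whenever equality holds, $\rho$ maps $[x,y]$ onto a segment, so that $\rho(sx+ty)=s\rho x+t\rho y$ for $s,t\geq 0$.

\subsection{Cones}

By a {\it cone} we mean a non-zero closed convex subset of $V$ stable under non-negative scalars.
The dimension of a convex set is the largest dimension of its intersection with an apartment.
Fix a cone $X$ of dimension $n$ and a subgroup $\Gamma$ of ${\rm Aut}\,\Delta$ preserving $X$.
A {\it centre} is a non-zero $\Gamma$-fixed point of $X$.
A point $x\in X$ is {\it opposed} if $x+y=0$ for some $y\in X$.
We denote by $U$ the set of unopposed points.

\begin{lemma}\label{ideal}
If $u\in U$ and $y\in X$, then $u+y\in U$.
In particular, $U$ is convex, and is either empty or dense in $X$.
\end{lemma}

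\begin{proof}
Suppose that $m=u+y$ has an opposite $m^-\in X$.
For small $\epsilon>0$ the points $m$ and $m_\epsilon=(1-\epsilon)u+y$ lie in one chamber.
Computing in an apartment containing this chamber and $m^-$, we see that $w=m_\epsilon+m^-\in X$ satisfies $m+w=m_\epsilon$ and $|w|=\epsilon|u|$.
By concavity, $\ip uw\leq\ip u{m_\epsilon}-\ip um=-\epsilon|u|^2$.
Hence $w/\epsilon$ is opposite to $u$, a contradiction.
\end{proof}

\begin{lemma}\label{proj}
Let $P_X:V\rightarrow X$ be the nearest point projection.
Then $\ip a{P_Xy}\geq\ip ay$ for all $a\in X$, $y\in V$.
\end{lemma}

\begin{proof}
Expand $d(ta,P_Xy)^2\leq d(ta,y)^2$ and let $t\rightarrow\infty$.
\end{proof}

We need the following result of Balser and Lytchak \cite[Prop. 1.4]{bl}:

{\it - A complete finite-dimensional CAT(1) space of radius at most $\pi/2$ has a point which is fixed by all of its isometries.}

\begin{lemma}\label{pole}
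Let $R\subset X$ be $\Gamma$-stable.
Suppose that $p\in X$ satisfies $\ip pa\geq 0$ for all $a\in R$, and that $\ip p\cdot$ is not identically zero on the cone $Y$ generated by $R$.
Then there is a centre.
\end{lemma}

\begin{proof}
By concavity $\ip p\cdot\geq 0$ on $Y$.
By Lemma \ref{proj} the same holds for $P_Yp$, and $P_Yp\neq 0$.
So the unit sphere of $Y$ has radius at most $\pi/2$.
\end{proof}

\subsection{Semistable families}

A {\it family} is a non-empty finite sequence $A=(a_1,\ldots,a_m)$ of non-zero points of $X$.
Put $f_A=\sum\ip{a_i}\cdot$.
We write $sA\cup tB$ for the concatenation of two rescaled families, omitting zero terms.
Following \cite{klm}, we call $A$ {\it semistable} if $f_A\leq 0$ on $X$.
By Lemma \ref{proj} this implies that $f_A\leq 0$ on $V$.
For semistable $A$, the set $Z_A=\{y\in X\,|\,f_A(y)=0\}$ is closed and convex.
Since $f_A$ is concave and homogeneous, it has a local maximum at $z\in X$ if and only if $A$ is semistable and $z\in Z_A$.

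For $A=(a,b)$ we have $f_A(a)+f_A(b)=|a+b|^2$.
Hence:
\begin{equation}\label{three}
\mbox{\it a semistable family with a term in $U$ has at least three terms.}
\end{equation}

Recall Hoffman's error bound \cite{hoffman}:

{\it - The distance from a point of $E$ to the solution set of a finite, consistent system of linear inequalities is at most a constant times the largest amount by which the point violates one of them.}

\begin{lemma}\label{hoff}
(a) Let $G\subset X$ have finitely many shapes, let $z\in X$, and put
$$S(G,z)=\{y\in X\,|\,\ip gy\geq\ip gz\mbox{ for all }g\in G\}.$$
There is a constant $c$ such that $d(y,S(G,z))\leq c\max(\{0\}\cup\{\ip gz-\ip gy\,|\,g\in G\})$ whenever $y\in X$ lies in a chamber containing $z$.

(b) If $A$ is semistable, then there is $\kappa>0$ such that $f_A(y)\leq-\kappa\,d(y,Z_A)$ for all $y\in X$.
\end{lemma}

\begin{proof}
On a chamber containing $y$ and $z$, the inequalities in (a) form a consistent linear system.
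Only finitely many such systems occur in $E$.
Hoffman's bound gives a solution in $V$ at the required distance from $y$, and we project it to $X$ using Lemma \ref{proj}.
For (b), argue in the same way with the inequality $f_A\geq 0$.
\end{proof}

The next lemma is a form of the Lagrange multiplier rule.

\begin{lemma}\label{mult}
Let $G,z$ be as above and let $0\neq q\in X$.
Suppose that $\ip qy\leq\ip qz$ for all $y\in S(G,z)$.
Then there is a semistable family $A=(q,t_1g_1,\ldots,t_mg_m)$, with $g_i\in G$ and $t_i>0$, such that $z\in Z_A$.
\end{lemma}

\begin{proof}
Put $w=z+q$.
If $C$ is a chamber containing $z$, then $\rho_Cw=z+\rho_Cq$.
It follows that $z$ maximizes $\ip q\cdot$ on a closed convex set containing $z$ if and only if it is the point of that set nearest to $w$.

For finite $G'\subset G$, let $y'$ be the point of $S(G',z)$ nearest to $w$.
By Lemma \ref{proj} it is also the nearest solution in $V$.
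Retracting onto a chamber containing $y'$, we see that $d(w,y')$ takes only finitely many values.
Choose $G'$ to make it maximal.
Then $y'$ is unchanged when $G'$ is enlarged, so $y'\in S(G,z)$ and $y'=z$.
We may therefore assume that $G$ is finite.

Consider the vectors $(s_h)$, indexed by $q$ and the elements of $G$, for which there is $y\in X\cap B(z,\epsilon)$ with $s_h\leq\ip hy-\ip hz$ for all $h$.
They form a convex set containing $0$.
By Lemma \ref{hoff}(a), for small $\epsilon$ it is disjoint from the open convex cone defined by $s_q>c|q|\max(\{0\}\cup\{-s_g\,|\,g\in G\})$.
A separating linear form has non-negative coefficients $t_h$, and $t_q>0$.
Thus $\sum t_h\ip h\cdot$ has a local maximum at $z$.
\end{proof}

\section{The Weyl group of a cone}\label{sec:weyl}

The construction in this section is analogous to that of the thick frame of a building \cite{scharlau}.
For related results on the local structure of convex subsets, see \cite{bl2}.

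\subsection{Developments}

Call a chamber $C$ {\it full} if $X\cap C$ has dimension $n$, and let $L_C\subset E_C$ be the span of $X\cap C$.
A point of the relative interior of $X\cap C$ is {\it generic}.
If ${\cal A}$ is an apartment containing $C$, then $X\cap{\cal A}$ also spans $L_C$.
It follows that $\rho_C(X)\subset L_C$, and that every point of $X$ lies in a full chamber.

For full chambers $C,C'$, the restriction of $\rho_C$ to $X\cap C'$ extends to a linear isometry $t_{CC'}:L_{C'}\rightarrow L_C$, with inverse $t_{C'C}$.
Fix a full chamber $C_0$ and put $L=L_{C_0}$.
Let $W\subset{\rm O}(L)$ be the group of all composites $t_{C_0C_1}t_{C_1C_2}\cdots t_{C_rC_0}$.
Each is the restriction of an element of $W_0$, so $W$ is finite.

\begin{lemma}
$W$ is generated by reflections.
\end{lemma}

\begin{proof}
Let $C,C',C''$ be full chambers, and let ${\cal A}$ be an apartment containing $C'$ and $C''$.
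The full chambers of ${\cal A}$ cut $X\cap{\cal A}$ into finitely many pieces, on each of which $\rho_C$ is a linear isometry.
If two pieces share a face of dimension $n-1$, then the two isometries agree or differ by a reflection, which is a composite of the maps $t$.
Any two pieces are joined by a chain of such steps.
Hence $t_{CC'}t_{C'C''}t_{C''C}$, transported to $L$, is a product of reflections in $W$.
These elements generate $W$.
\end{proof}

A {\it development} at $C$ is a map $t_{C_0C_1}\cdots t_{C_rC}\circ\rho_C:X\rightarrow L$.
It is {\it exact} at the points of $X\cap C$, in the sense that equality holds there in (\ref{retr}).
The developments at $C$ form one $W$-orbit.
If $y\in X\cap C'$ then $\rho_Cy=t_{CC'}y$; so the $W$-orbit of $\rho y$ is the same for all developments $\rho$.
Fix a set $\Pi$ of simple roots for $W$.
The dominant element $\bar y$ of this orbit is the {\it type} of $y$.

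Using a development exact at $a$, we find for any $a,b\in X$ an element $w\in W$ such that $\ip ab=(\bar a,w\bar b)$ and such that $a+b$ has type conjugate to $\bar a+w\bar b$.
For brevity we also say that a point has type $v$ if its type is $W$-conjugate to $v$.
Since $\Gamma$ permutes the full chambers, each element of $\Gamma$ acts on types through an isometry of $L$ normalizing $W$.

\subsection{Local structure}

Let $z\in X$.
Put $D(z)=\{\alpha\in\Pi\,|\,(\alpha,\bar z)=0\}$ and $M(z)=D(z)^\perp$, and let $W_z$ be the stabilizer of $\bar z$ in $W$.
A development $\rho$ is {\it adapted} to $z$ if it is exact at $z$ and $\rho z=\bar z$.

\begin{lemma}\label{local}
(a) If $\rho,\rho'$ are adapted to $z$, then $\rho'a\in W_z\,\rho a$ for all $a\in X$.
Hence the orthogonal projection $\pi_z(a)$ of $\rho a$ to $M(z)$ is independent of $\rho$.

(b) Let $y\in X$ be sufficiently close to $z$.
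Then $D(y)\subseteq D(z)$, and a development adapted to $y$ is adapted to $z$.
If $D(y)=D(z)$, then $\pi_y=\pi_z$ and $\ip ay=(\pi_za,\bar y)$ for all $a\in X$.
\end{lemma}

\begin{proof}
The images $\bar z+\epsilon\rho a$ and $\bar z+\epsilon\rho'a$ of $z+\epsilon a$ are $W$-conjugate.
For small $\epsilon$ the conjugating element must fix $\bar z$, which gives (a).
If $\rho$ is adapted to $y$, then it is exact at $z$, and $\rho z$ is a point of the finite set $W\bar z$ close to the dominant chamber.
So $\rho z=\bar z$, and (b) follows.
\end{proof}

For $a,b\in X$, let $\ip ab_z$ be the derivative of $\ip b{z+\epsilon a}$ at $\epsilon=0^+$.
If $\rho$ is adapted to $z+\epsilon a$ for small $\epsilon>0$, then $\ip ab_z=(\rho a,\rho b)$.
This is also the coefficient of $\epsilon^2$ in $\ip{z+\epsilon a}{z+\epsilon b}$, so it is symmetric in $a$ and $b$.
From (\ref{retr}) we obtain:
\begin{equation}\label{locineq}
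\ip ab_z\geq\ip ab,\quad\mbox{and equality implies }\pi_z(sa+tb)=s\pi_za+t\pi_zb\;\;(s,t\geq 0).
\end{equation}
Moreover, if $A$ is semistable and $z\in Z_A$, then
\begin{equation}\label{deriv}
\textstyle\sum_{a\in A}\ip ab_z\leq 0\quad\mbox{for all }b\in X.
\end{equation}

\begin{lemma}\label{move}
For all sufficiently small $v\in M(z)$ there is $y\in X$ such that $d(y,z)\leq 2|v|$ and $\ip ay\geq(\pi_za,\bar z+v)$ for all $a\in X$.
\end{lemma}

\begin{proof}
Let $B$ be a small closed ball in $X$ about $z$.
By Lemma \ref{local}(b) and (\ref{retr}), $\pi_z(sy+ta)=s\pi_zy+t\pi_za$ for $y\in B$, $a\in X$ and $s,t\geq 0$.
So $\phi(y)=(\pi_zy,\bar z+v)-|y|^2/2$ is strongly concave on $B$, and attains its maximum at some point $y$.
Up to a constant, $\phi(y)=-|\bar y-\bar z-v|^2/2$.
Comparing with $\phi(z)$, we get $d(y,z)\leq 2|v|$.
Thus $y+ta\in B$ for small $t>0$, and the result follows on differentiating $\phi(y+ta)$.
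\end{proof}

\subsection{Relations}

A family $A$ is a {\it relation at $z$} if $\sum_{a\in A}\pi_za=0$.
This implies that $f_A(z)=0$.

\begin{lemma}\label{thresh}
(a) If $A$ is semistable and $z\in Z_A$, then $A$ is a relation at $z$.

(b) Let $A,B$ be relations at $z$ such that $A$ is semistable and $B$ is not.
There is $s\in[0,1)$ such that $A_s=(1-s)A\cup sB$ is semistable, and $Z_{A_s}$ contains points $y$ arbitrarily close to $z$ with $D(y)\subsetneq D(z)$.
\end{lemma}

\begin{proof}
For (a), apply Lemma \ref{move} with $v=\epsilon\sum\pi_za$.
We get $0\geq f_A(y)\geq\epsilon|\sum\pi_za|^2$.

For (b), take the largest $s$ for which $A_s$ is semistable.
If the assertion fails, then $f_B$ vanishes on a neighbourhood of $z$ in $Z_{A_s}$ by Lemma \ref{local}(b).
By concavity $f_B\leq 0$ on $Z_{A_s}$.
As $f_B$ is Lipschitz, Lemma \ref{hoff}(b) shows that $f_{A_s}+\epsilon f_B\leq 0$ for small $\epsilon>0$.
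This contradicts the choice of $s$.
\end{proof}

\section{Balanced points}\label{sec:bal}

From now on we assume that $U\neq\emptyset$.
A point $z$ is {\it balanced} if $z\in Z_A$ for some semistable family $A$ with a generic term.
It is {\it extremal} if, in addition, $D(z)$ has the least cardinality among all balanced points.

In this section $z$ is extremal, and $A$ is as in the definition.
We write $D,M,\pi$ for $D(z),M(z),\pi_z$, and fix $\rho$ adapted to $z$.
Let $\sigma$ be the set of dominant vectors in $M$, and $\sigma^\circ$ its interior.

\begin{lemma}\label{extremal}
(a) Every relation at $z$ is semistable.

(b) $\pi(U)$ is not contained in a closed half-space of $M$.

(c) $\pi(U)\cap-\pi(U)=\emptyset$.
\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{thresh}, since $A_s$ has a generic term.
Then (c) follows from (\ref{three}).
Let $q$ be a generic term of $A$.
The convex cone generated by $\pi(X)$ contains $-\pi q$ and a neighbourhood of $\pi q$, so it equals $M$.
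Since $U$ is dense in $X$, this proves (b).
\end{proof}

\begin{proposition}\label{face}
There is an isometric embedding $\sigma\rightarrow X$, $v\mapsto y_v$, such that $\ip a{y_v}=(\pi a,v)$ and $\rho(a+y_v)=\rho a+v$ for all $a\in X$.
\end{proposition}

\begin{proof}
Let $Y$ be the set of $y\in Z_A$ with $D(y)=D$ and $\pi_y=\pi$.
For $y\in Y$ we have $\pi y=\bar y$ and $\ip ay=(\pi a,\bar y)$.
Hence $y\mapsto\bar y$ maps $Y$ isometrically into $\sigma^\circ$.
The image is closed in $\sigma^\circ$, by completeness and Lemma \ref{local}(b).

We claim that it is open.
Let $y\in Y$, and let $y'$ be given by Lemma \ref{move} for $y$ and a small $v\in M$.
Summing the inequalities over $A$ shows that $y'\in Z_A$.
So $y'$ is balanced, whence $D(y')=D$ and $y'\in Y$.
Now $(\pi a,\bar y'-\bar y-v)\geq 0$ for all $a\in X$, and so $\bar y'=\bar y+v$ by Lemma \ref{extremal}(b).

Thus the image is $\sigma^\circ$, and the inverse map extends to $\sigma$.
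Since $\pi y_v=v$ and $|y_v|=|v|$, we have $\rho y_v=v$.
Equality therefore holds in (\ref{retr}) for the pair $a,y_v$.
\end{proof}

We must also keep track of which points of this face are unopposed.
Let $\tau$ be a maximal face of $\sigma$ whose relative interior contains a vector $v_0$ with $y_{v_0}$ opposed.
(The smallest face $L^W$ has this property.)
We obtain a partition $\Pi=D\sqcup T\sqcup J$, where $T$ is the set of simple roots which do not vanish on $\tau$.

\begin{proposition}\label{types}
(a) Suppose $v\in L$ is orthogonal to $D$, and that the numbers $(v,\alpha)$, $\alpha\in J$, are non-negative and not all zero.
Then $U$ contains a point of type $v$.

(b) $J$ has at least three elements.
\end{proposition}

\begin{proof}
By Lemma \ref{ideal} and Prop. \ref{face}, $\rho(U)+\sigma\subseteq\rho(U)$.
Let $y^-\in X$ be opposite to $y=y_{v_0}$.
Then $(\pi y^-,v_0)=-|v_0|^2$, so $\rho y^-=-v_0$.
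Let $a\in U$.
For small $\epsilon$ the three points $\epsilon a+y$, $y$ and $y^-$ lie in one apartment.
Hence equality holds in (\ref{retr}) for the pair $\epsilon a+y,\,y^-$, and
$$\rho\big((\epsilon a+y)+sy^-\big)=\epsilon\rho a+(1-s)v_0\quad\mbox{for all }s\geq 0.$$
It follows that $\rho(U)$ is stable under translation by the linear span of $\tau$.

If $v$ is as in (a), then for large $s$ the vector $v+sv_0$ is interior to a face of $\sigma$ strictly containing $\tau$.
So $y_{v+sv_0}\in U$, and $v\in\rho(U)$.

Now consider the image of $\pi(U)$ in $M/{\rm span}\,\tau$, a space of dimension $|J|$.
It is connected and stable under positive scalars.
By Lemma \ref{extremal} it is disjoint from its negative, and lies in no closed half-space.
There is no such set in dimension at most 2.
\end{proof}

\section{Critical points}\label{sec:crit}

In this section we assume that there is no centre.
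Let $F$ be a $\Gamma$-stable subset of $U$ with finitely many shapes, and put
$$\tilde K=\{y\in V\,|\,\ip ay\geq-1\mbox{ for all }a\in F\},\qquad K=\tilde K\cap X.$$
We assume that $K$ is bounded.
We will use the norm as a Morse function on $K$, in the manner of the Morse theory for affine complexes of \cite{bb}.
As $X$ need not be locally compact, all estimates have to be uniform.

\subsection{An expanding map}

Subdivide $E$ by the walls and by the hyperplanes $(b,\cdot)=-1$, where $b$ runs through the shapes of $F$.
This induces a subdivision of $V$ into convex polyhedral cells, modelled on finitely many cells of $E$.
The convex set $\tilde K$ is a union of closed cells.

A non-zero $x\in\tilde K$ is {\it critical} if $\ip xy\leq|x|^2$ for all $y\in\tilde K$.
In this case $x$ is the foot of the perpendicular from $0$ to the affine hull of its open cell.
So the critical points have finitely many shapes.
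For critical $x$, let $N_x$ be the convex set $\{y\in\tilde K\,|\,\ip xy=|x|^2\}$.
Note that $|y|^2=|x|^2+d(x,y)^2$ on $N_x$.

For $y\in\tilde K$ and $1\leq s\leq 2$, let $\Phi_s(y)$ be the point of $\tilde K$ nearest to $sy$.
This is a $\Gamma$-equivariant Lipschitz homotopy (on bounded sets) from the identity to $\Phi=\Phi_2$.
It preserves $K$ by Lemma \ref{proj}.
The inequality $d(sy,y)^2\geq d(sy,\Phi_sy)^2+d(\Phi_sy,y)^2$ for a projection gives
\begin{equation}\label{grow}
|\Phi_sy|\geq|y|,\qquad|\Phi y|^2\geq|y|^2+3\,d(y,\Phi y)^2.
\end{equation}

\begin{lemma}\label{model}
For all sufficiently small $\delta>0$ the following hold.

(a) If $x$ is critical, $y\in N_x$ and $d(x,y)\leq 2\delta$, then $\Phi_sy=x+s(y-x)$, computed in a cell containing $x$ and $y$.

(b) If $x$ is critical, then $\Phi$ maps $\tilde K\cap B(x,\delta)$ into $N_x\cap B(x,2\delta)$.

(c) For each $r>0$ there is $\eta>0$ with the following property.
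If $y\in\tilde K$, $r-\eta\leq|y|\leq r+\eta$ and $d(y,\Phi y)\leq\eta$, then $y\in B(x,\delta/2)$ for some critical $x$ of norm $r$.
\end{lemma}

\begin{proof}
Choose $\delta$ so that the subdivision is conical about each critical point out to distance $5\delta$.
In (a), the point $x+s(y-x)$ lies in $N_x$, at distance $(s-1)|x|$ from $sy$.
No point of $\tilde K$ is nearer, since $\ip x\cdot$ is $|x|$-Lipschitz.

For (b), put $w=\Phi y$.
As $\Phi$ is 2-Lipschitz and fixes $x$, we have $w\in B(x,2\delta)$.
Let $e$ be the smallest closed cell containing $w$, let $C\supset e$ be a chamber, and let $w'$ be the point of $e\cap N_x$ nearest to $w$.
By Hoffman's bound $(x,w'-w)\geq\kappa|w'-w|$, with $\kappa>0$ independent of $x$ and $e$.
But $(2\rho_Cy-w,w'-w)\leq 0$ by the definition of $w$, and $2\rho_Cy-w$ is within $4\delta$ of $x$.
So $w=w'$ if $4\delta<\kappa$.

For (c), consider a sequence with $|y_i|\rightarrow r$ and $d(y_i,w_i)\rightarrow 0$, where $w_i=\Phi y_i$.
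Passing to a subsequence, we may assume that the open cells $e_i$ of the $w_i$ have the same model, and that the images of the $w_i$ in it converge.
Let $x_i\in\overline{e_i}$ correspond to the limit.
Then $|x_i|=r$ and $d(x_i,y_i)\rightarrow 0$.
It suffices to show that $x_i$ is critical for large $i$.

Let $e\supset e_i$ be a closed cell of $\tilde K$, contained in a chamber $C$.
Then $(2\rho_Cy_i-w_i,y-w_i)\leq 0$ for all $y\in e$.
If the model of $e$ occurs for infinitely many $i$, then in the limit we obtain $(x_i,y-x_i)\leq 0$ on $e$.
Taking $y$ in $e_i$ on either side of $w_i$, we also find that $(x_i,\cdot)$ is constant on $e_i$.
There are only finitely many models.
Hence for large $i$ the concave function $\ip{x_i}\cdot$ on $\tilde K$ has a local maximum at $w_i$, with value $|x_i|^2$.
Thus $x_i$ is critical.
\end{proof}

Fix such a $\delta$, so small that critical points have norm greater than $\delta$ and mutual distances greater than $2\delta$.

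\subsection{Actions on trees}

A critical point $x$ is {\it essential} if $x\in X$, the set $N_x\cap X$ has dimension at least 2, and every segment in $N_x\cap X$ ending at $x$ can be prolonged within $N_x\cap X$.

\begin{proposition}\label{tree}
There exists an essential critical point.
\end{proposition}

\begin{proof}
Suppose not.
Put $\Omega_s=\{y\in K\,|\,|y|>s\}$.
We say that a $\Gamma$-orbit is {\it bounded in} a set if any two of its points are joined in that set by a path, with a uniform bound on the lengths.
Call $s>0$ {\it admissible} if $H_1(\Omega_s)=0$ and some orbit is bounded in $\Omega_s$.

For small $s$, the set $\Omega_s$ retracts radially onto a sphere in $X$.
This sphere contracts along geodesics to an unopposed point, so $s$ is admissible.
For large $s$ the set $\Omega_s$ is empty.
Let $r$ be the supremum of the admissible numbers, and let $\eta$ be as in Lemma \ref{model}(c).
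Choose an admissible $s>r-\eta$, and choose $r'\in(r,r+\eta]$ with $r'^2<r^2+\delta^2/4$.
We will show that $r'$ is admissible.
Write $\Omega=\Omega_{r'}$.
Below, $x$ ranges over the critical points of norm $r$ in $V$.

{\bf Step 1. The sets $\Omega\cap B(x,\delta)$.}

Let $S_x$ be the set of points of $N_x\cap X$ at distance $2\delta$ from $x$; it is contained in $\Omega$.
By Lemma \ref{model}(a), any point of $N_x\cap X\cap B(x,2\delta)$ other than $x$ can be pushed radially to $S_x$ without leaving $X$.
If $y,y'\in S_x$ and $x\notin[y,y']$, then pushing out $[y,y']$ gives a path in $S_x$ of length at most $2\pi\delta$, which depends continuously on its endpoints.

Since $x$ is not essential, there are two possibilities.
Either some $y\in S_x$ satisfies $x\notin[y,y']$ for all $y'\in S_x$, or else $S_x$ is discrete (perhaps empty).
In both cases the path components of $S_x$ are contractible, with uniformly bounded intrinsic diameter.

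By Lemma \ref{model}(b), we can deform $\Omega\cap B(x,\delta)$ into $S_x$ inside $\Omega$, along paths of bounded length.
Consequently $H_1(\Omega\cap B(x,\delta))\rightarrow H_1(\Omega)$ is zero.
Moreover, two points in one path component of $\Omega\cap B(x,\delta)$ are joined in $\Omega$ by a path of uniformly bounded length.

{\bf Step 2. A forest.}

Let $\Theta$ be the union of $\Omega$ and the sets $\Omega_s\cap N_x\cap B(x,\delta)$.
It is stable under all of the maps $\Phi_t$.
By (\ref{grow}) and Lemma \ref{model}(b),(c), there is an integer $l$ with $\Phi^l(\Omega_s)\subseteq\Theta$.
Hence the inclusion $\Theta\rightarrow\Omega_s$ is a homotopy equivalence, so $H_1(\Theta)=0$.
Also, some orbit is bounded in $\Theta$.

Cover $\Theta$ by the open sets $\Omega$ and $\Theta'=\bigcup_x\Theta\cap B(x,\delta)$.
By Step 1 and the Mayer--Vietoris sequence, $H_1(\Omega)=0$ and $H_0(\Omega\cap\Theta')\rightarrow H_0(\Omega)\oplus H_0(\Theta')$ is injective.
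Form the bipartite graph whose vertices are the path components of $\Omega$ and of $\Theta'$, and whose edges are those of $\Omega\cap\Theta'$.
The injectivity means that this graph is a forest.

{\bf Step 3. A bounded orbit.}

Each point of $\Theta\setminus\Omega$ lies in some $B(x,\delta/2)$.
So an arc in $\Theta$ of length less than $\delta/2$ lies in $\Omega$ or in $\Theta'$.
It follows that $\Gamma$ has a bounded orbit in the forest, and fixes a vertex of its convex hull.
If this vertex is a component of $\Theta'$, then $\Gamma$ fixes the corresponding point $x$.
Since $d(x,X)<\delta<|x|$, the point $P_Xx$ is then a centre, contrary to assumption.

So the vertex is a component $\Omega^0$ of $\Omega$.
It is met by one of the paths joining points of our orbit.
Hence it contains a point $y$ whose orbit is bounded in $\Theta$.
A path of bounded length from $y$ to $\gamma y$ determines a closed walk of bounded length in the forest.
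Each excursion of this walk from $\Omega^0$ returns along the edge by which it left.
By Step 1, the corresponding part of the path can be replaced by a path of bounded length in $\Omega$.
Thus $\Gamma y$ is bounded in $\Omega$, and $r'$ is admissible.
This contradicts the definition of $r$.
\end{proof}

\subsection{A short relation}

\begin{theorem}\label{short}
There is a balanced point $z$ with $\dim M(z)\geq 5$.
It can be chosen so that, if $\dim M(z)=5$, there are $a_1,a_2,a_3\in F$ and positive $t_1,t_2,t_3$ with sum $1$ for which
$$\xi=-\textstyle\sum t_i\pi_za_i\mbox{ is dominant,}\quad\mbox{and}\quad(\pi_za_i,\xi)=-|\xi|^2\;\;(i=1,2,3).$$
\end{theorem}

\begin{proof}
Let $x$ be an essential critical point, let $N=N_x\cap X$, and let $j=\dim N\geq 2$.
Choose a chamber containing $x$ which meets $N$ in a set $Q$ of dimension $j$.
Choose $z_0$ in the relative interior of $Q$, close to $x$ and in general position.
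Then a development adapted to $z_0$ is adapted to $x$, and maps $Q$ linearly into $M(z_0)$.
Let $F_0=\{a\in F\,|\,\ip a{z_0}=-1\}$.
For $a\in F_0$ the linear function $\ip a\cdot$ is constant on $Q$.
The other inequalities defining $K$ hold throughout a neighbourhood of $z_0$.

If $y\in S(F_0,z_0)$ is close to $z_0$, then $y\in K$, so $\ip xy\leq\ip x{z_0}$.
By concavity this holds on all of $S(F_0,z_0)$.
Call a family {\it special} if it has the form $(x,t_1a_1,\ldots,t_ma_m)$ with $a_i\in F_0$.
By Lemma \ref{mult}, $z_0\in Z_B$ for some special semistable family $B$.

Next we show that $z_0$ is balanced.
Since $Q$ has the same dimension as $N$, it is a neighbourhood of $z_0$ in $N$.
The segment $[z_0,x]$ can be prolonged in $N$.
So in a suitable apartment $N$ contains points $x\pm e_1,\ldots,x\pm e_j$, where the $e_i$ span the directions of $Q$.
Let $G$ consist of these points, $x$ and $F_0$.
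A point of $S(G,z_0)$ close to $z_0$ lies in $K$, hence in $N$, hence in $Q$; and the inequalities for the $x\pm e_i$ force it to equal $z_0$.
By convexity $S(G,z_0)=\{z_0\}$.
Now apply Lemma \ref{mult} with $q$ generic.

Consider the balanced points $z$ in a small open ball about $z_0$ which lie in $Z_B$ for some special semistable family $B$.
Choose one for which $D(z)$ is minimal.
We claim that every special relation $B'$ at $z$ is semistable.
Suppose not, and let $A$ be a semistable family with a generic term such that $z\in Z_A$.
Apply Lemma \ref{thresh}(b) to $\epsilon A\cup B$ and $B'$.
We obtain $s_\epsilon<1$ and a balanced point $z_\epsilon$ close to $z$, with $D(z_\epsilon)\subsetneq D(z)$, which maximizes
$$f_\epsilon=(1-s_\epsilon)(\epsilon f_A+f_B)+s_\epsilon f_{B'}\leq 0.$$
Let $\epsilon\rightarrow 0$ along a sequence for which $s_\epsilon$ converges.
The limit of $f_\epsilon$ is $f_{B''}$ for a special semistable family $B''$, and the Lipschitz constant of $f_\epsilon-f_{B''}$ tends to zero.
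By Lemma \ref{hoff}(b), $z_\epsilon\in Z_{B''}$ for small $\epsilon$.
This contradicts the choice of $z$, and proves the claim.

Let $\rho$ be adapted to $z$, and put $k=\dim M(z)$.
The span of $\rho(Q)$ has dimension $j+1$, and every $\pi_za$ with $a\in F_0$ has the same projection $-\bar x/|x|^2$ to it.
Let $\pi'a$ be the component of $\pi_za$ in its orthogonal complement, which has dimension $k-j-1$.
As $B$ is a relation at $z$, the convex hull of $\pi'(F_0)$ contains $0$.
By Carath\'eodory's theorem there is a special relation $(x,t_1a_1,\ldots,t_ma_m)$ at $z$ with $m\leq k-j$.
It is semistable by the claim.

Every chamber containing $z$ contains $x$.
So replacing the first two terms by $x+t_1a_1\in U$ does not change the associated function near $z$, and the new family is again semistable.
By (\ref{three}), $m\geq 3$.
Hence $k\geq j+3\geq 5$.
If $k=5$ then $m=3$, and we rescale the $t_i$ to have sum 1.
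The vector $\xi$ is then a positive multiple of $\bar x$.
The three numbers $(\pi_za_i,\xi)$ are equal, and their weighted mean is $-|\xi|^2$.
\end{proof}

\section{Root points}\label{sec:root}

Suppose now that $W$ is irreducible of rank $n\geq 5$, hence of type $A$, $B$, $D$ or $E$.
We scale the (long) roots to have squared length 2, and use the standard coordinates $\varepsilon_1,\ldots,\varepsilon_n$ in types $B_n$ and $D_n$.
A vector of $L$ is {\it small} if it is a root or is $W$-conjugate to one of the following:
$$\omega_1,\omega_n\;(A_n);\qquad\varepsilon_1\;(D_n);\qquad\omega_1,\omega_6\;(E_6);\qquad\omega_7\;(E_7).$$
Root points are also used in \cite{mw}, where they are treated by means of root groups.
The argument below is a geometric version of the fact that a closed set of roots with no opposite pair lies in a half-space.

\begin{proposition}\label{small}
If $U$ contains a point of small type, then there is a centre.
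\end{proposition}

\begin{proof}
Suppose there is no centre.
Let $R$ be the set of points of $U$ whose type is a root of squared length 2, and assume first that $R\neq\emptyset$.
Let $q\in R$.
By Lemma \ref{pole}, $\ip q\cdot$ vanishes on $S(R,0)$.
So by Lemma \ref{mult} there is a semistable family $A$ of positive multiples of points of $R$.
Choose such an $A$, and $z\in Z_A$, with $D(z)$ minimal.
By Lemma \ref{thresh}, every relation at $z$ between positive multiples of points of $R$ is semistable.

The vectors $\pi_za$, $a\in R$, lie in the rational span of the roots.
Hence there is a relation $(a_1,\ldots,a_m)$ at $z$ with all $a_i\in R$, repetitions being allowed.
Take $m$ minimal.
By (\ref{deriv}), $\ip{a_1}{a_i}_z<0$ for some $i\neq 1$.
Both $\ip{a_1}{a_i}_z$ and $\ip{a_1}{a_i}$ are integers, and $a_1$ is unopposed.
Therefore
$$-1\geq\ip{a_1}{a_i}_z\geq\ip{a_1}{a_i}\geq-1.$$
It follows that $a_1+a_i\in R$, and that $\pi_z(a_1+a_i)=\pi_za_1+\pi_za_i$ by (\ref{locineq}).
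This gives a shorter relation.
So $R$ is empty.

Now let $R'$ be the $\Gamma$-stable set of points of $U$ of small type.
By Lemma \ref{ideal}, the sum of two points of $R'$ is neither zero nor a root of squared length 2.
In each case we find a point $p$ to which Lemma \ref{pole} applies.

{\it Types $B_n,D_n,E_7$.}
The condition just stated excludes all negative inner products in $R'$.
Take any $p\in R'$.

{\it Type $A_n$.}
The sum of two points of types $\omega_1$ and $\omega_n$ is zero or a root, so we may assume that only $\omega_1$ occurs.
Choose $p\in U$ of type $\omega_i$ with $i$ maximal.
If $a\in R'$ and $\ip ap\leq 0$, then $p+a$ is zero or of type $\omega_{i+1}$.
Hence $\ip ap>0$ for all $a\in R'$.

{\it Type $E_6$.}
Two points of $R'$ of different types have inner product $2/3$.
Two of the same type have inner product $4/3$, $1/3$ or $-2/3$, and in the last case their sum has the other type.
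If only one type occurs, take any $p\in R'$.
Otherwise let $p$ be the sum of two points of different types.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Reduction to rank seven}

Suppose that Thm. \ref{main} is false for $\Delta$.
Choose a counterexample $(X,\Gamma)$ for which $n=\dim X=\dim\Sigma+1$ is least.

Let $F\subset U$ be non-empty and $\Gamma$-stable, with finitely many shapes.
The cone $Y$ generated by $F$ is a counterexample, so it has dimension $n$.
Hence no non-zero point of $X$ is orthogonal to $Y$.
By Lemma \ref{pole} we have $S(F,0)=\{0\}$, and so $K$ is bounded by Lemma \ref{hoff}(a).
Thus Thm. \ref{short} applies to every such $F$.
In particular extremal points exist, and satisfy $\dim M\geq 5$.
By Prop. \ref{types}, $U$ contains a point $u$ whose type is a fundamental weight.

\begin{lemma}
$W$ acts irreducibly on $L$, and $5\leq n\leq 7$.
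\end{lemma}

\begin{proof}
Let $L_1,L_2,\ldots$ be the spans of the irreducible components of $\Pi$, with $\bar u\in L_1$.
The sets $X_i=\{y\in X\,|\,\bar y\in L_i\}$ are closed, convex and mutually orthogonal, and are permuted by $\Gamma$.
If $L_1\neq L$, then $\dim X_1<n$, so the stabilizer of $X_1$ fixes a point $0\neq p\in X_1$.
Distinct points of $\Gamma p$ are orthogonal, and Lemma \ref{pole} gives a centre.
Hence $L_1=L$.

Write $E=\bigoplus E_i$ according to the irreducible factors of $\Delta$.
Since $W$ is induced by a subgroup of $W_0$, the kernel of each projection $L\rightarrow E_i$ is $W$-stable.
So one of these projections is injective.
Under either hypothesis of Thm. \ref{main} we conclude that $n\leq 7$.
\end{proof}

Let $\Lambda\subset L$ be the weight lattice in types $A$ and $E$, and ${\mathbb Z}^n$ in types $B$ and $D$.
It is stable under the normalizer of $W$ in ${\rm O}(L)$.
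The points of $X$ with type in $\Lambda$ will be called {\it lattice points}; they are closed under addition.
Let $\nu$ be the least squared length of a lattice point of $U$, and let $F$ be the set of lattice points of $U$ attaining it.

We fix an extremal point $z$.
If $\dim M(z)=5$, we take it to be the point provided by Thm. \ref{short} for this set $F$.
Let $\Pi=D\sqcup T\sqcup J$ as in Sect. \ref{sec:bal}.
Then $|D|\leq n-5$ and $|J|\geq 3$.
By Prop. \ref{small}, no vector $v$ as in Prop. \ref{types}(a) is small.

\begin{lemma}\label{cases}
We have $n=7$ and $|D|=2$.
Moreover:

(a) In types $B_7$ and $D_7$, $\nu=3$, and either $D=\{1,2\}$ or $1\notin D$.

(b) In type $E_7$, either $7\notin D$, or else $D=\{d,7\}$ with $d\in\{1,3,4\}$, $2\in J$ and $\nu=7/2$.
\end{lemma}

\begin{proof}
In the classical types let $i$ be the least node of $J$, and let $i'$ be the greatest element of $T\cup\{0\}$ below $i$.
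All nodes strictly between them lie in $D$.
Prop. \ref{types}(a) applies to $\omega_i-\omega_{i'}$, where $\omega_0=0$.

{\it Type $A_n$.}
Since $\omega_i-\omega_{i-1}$ is small, $i-1\in D$.
By symmetry the node following the greatest node of $J$ lies in $D$.
Hence $|D|=2$ and $n=7$.

{\it Types $B_n$, $D_n$.}
Here $i\leq n-2$, so $\omega_i-\omega_{i'}=\varepsilon_{i'+1}+\ldots+\varepsilon_i$.
This vector is not small, so $i-i'=3$, $D=\{i'+1,i'+2\}$ and $n=7$.
All shorter non-zero vectors of ${\mathbb Z}^7$ are small, whence $\nu=3$.

{\it Types $E_6$, $E_7$.}
We have three constraints:

(i) $J$ contains no end node, except possibly the node 2 of $E_7$.

(ii) A node $t\in T$ which is adjacent to $J$ is also adjacent to $D$.

(iii) Each connected component of $J$ is adjacent to $D$.

Indeed, otherwise Prop. \ref{types}(a) would apply to a small fundamental weight, to $-\alpha_t$, or to the highest root of the component, respectively.

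By (iii), $D\neq\emptyset$.
Suppose $|D|=1$.
Since the diagram is a tree, (ii) and (iii) show that each component of $J$ is a component of $\Pi\setminus D$.
Then (i) gives $J\subseteq\{2\}$, which is impossible.
So $|D|=2$ and the type is $E_7$.

Suppose $D=\{d,7\}$, and note that $|T|\leq 2$.
If $d=1$ and $2\in T$, then (ii) gives $T=\{2,4\}$, and (ii) fails for $t=4$.
If $d\neq 1$, then $1\in T$ by (i).
If $d=3$ and $2\in T$, then $T=\{1,2\}$, and (ii) fails for $t=2$.
If $d\notin\{1,3\}$, then (ii) gives first $T=\{1,3\}$ and then $d=4$.
Hence $d\in\{1,3,4\}$ and $2\in J$.
Finally, $|\omega_2|^2=7/2$, and all shorter non-zero weights are small.
\end{proof}

\subsection{Shortest vectors}

We now have $\dim M=5$.
Let $a_i,t_i,\xi$ be as in Thm. \ref{short}.
The family $(y_\xi,t_1a_1,t_2a_2,t_3a_3)$ is a relation at $z$, so it is semistable.
Put $c_{ij}=\ip{a_i}{a_j}_z$.

\begin{lemma}\label{ineq}
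(a) $(\pi a_i,v)\geq-|v|^2/2$ for all $v\in\Lambda\cap\sigma$.

(b) For $i\neq j$, $\ip{a_i}{a_j}\geq-\nu/2$, and $c_{ij}-\ip{a_i}{a_j}$ is a positive integer.

(c) $|\xi|^2\geq\sum_{i,j}t_it_jc_{ij}\geq 2/3$.
\end{lemma}

\begin{proof}
The points $a_i+y_v$ and $a_i+a_j$ are lattice points of $U$, so they have squared length at least $\nu$.
This gives (a) and the first part of (b).

Both $c_{ij}$ and $\ip{a_i}{a_j}$ have the form $(\bar a_i,w\bar a_j)$ with $w\in W$, so they differ by an integer.
Suppose that $c_{12}=\ip{a_1}{a_2}$, say.
By (\ref{locineq}), $\pi(t_1a_1+t_2a_2)=-\pi(t_3a_3+y_\xi)$, contrary to Lemma \ref{extremal}(c).
This proves (b).

By (\ref{deriv}), $\sum_jt_jc_{ij}\leq-(\pi a_i,\xi)=|\xi|^2$, which gives the first inequality in (c).
Put $s=\sum t_i^2\geq 1/3$.
By (b) the double sum is at least $\nu s+(1-\nu/2)(1-s)$.
This is increasing in $s$, since $\nu\geq 7/8$, and equals $2/3$ at $s=1/3$.
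\end{proof}

The upper bounds on $\xi$ given by (a) now dispose of all but one case.

{\it Type $A_7$.}
Let $\varrho$ be the half-sum of the positive roots.
For $i\notin D$ we have $(\xi,\omega_i)\leq|\omega_i|^2/2=(\varrho/8,\omega_i)$.
As functions of $i\in\{0,\ldots,8\}$ vanishing at both ends, the left side is affine at the nodes of $D$ and the right side is concave.
So the inequality holds for all $i$.
Since $\xi$ and $\varrho$ are dominant, $|\xi|^2\leq(\xi,\varrho/8)\leq|\varrho/8|^2=21/32$.
This is less than $2/3$.

{\it Types $B_7$, $D_7$.}
Here $\nu=3$ and inner products of lattice points are integers.
So $c_{ij}\geq 0$, and $|\xi|^2\geq 3\sum t_i^2\geq 1$.
If $1\notin D$, then $(\pi a_i,\varepsilon_1)\geq 0$, which forces $\xi=0$.
If $D=\{1,2\}$, then $(\pi a_i,\omega_3)\geq-1$.
The first three coordinates of $\xi$ are equal, hence at most $1/3$, and so $|\xi|^2\leq 7/9$.

{\it Type $E_7$.}
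We use the following values \cite{bourbaki}:
$$\begin{array}{c|ccccccc}
j&1&2&3&4&5&6&7\\ \hline
|\omega_j|^2&2&7/2&6&12&15/2&4&3/2\\
(\omega_j,\omega_1)&2&2&3&4&3&2&1\\
(\omega_j,\omega_2)&2&7/2&4&6&9/2&3&3/2\\
(\omega_j,\omega_7)&1&3/2&2&3&5/2&2&3/2
\end{array}$$
An inequality $(\xi,\omega_i)\leq c$ cuts out a simplex in $\sigma$, on which the norm is greatest at a vertex.
If $7\notin D$, then $(\pi a_i,\omega_7)\in\frac12{\mathbb Z}$ is at least $-3/4$.
So $(\xi,\omega_7)\leq 1/2$, and $|\xi|^2\leq 1/2$, a contradiction.

Thus $D=\{d,7\}$ and $\nu=7/2$.
The points of $F$ have type $\omega_2$, and inner products between conjugates of $\omega_2$ lie in $\frac12+{\mathbb Z}$.
If $d=1$ we use the bound $(\xi,\omega_2)\leq 3/2$, and if $d\neq 1$ the bound $(\xi,\omega_1)\leq 1$.
In both cases the table gives
\begin{equation}\label{upper}
|\xi|^2\leq 1,\quad\mbox{with equality only if }\xi=\omega_6/2.
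\end{equation}
By Lemma \ref{ineq}(b), $c_{ij}\geq-1/2$.
Suppose that $c_{12}\geq 1/2$, say, and put $s=t_1+t_2$.
Then
$$|\xi|^2\geq 2s^2+\tfrac72(1-s)^2-s(1-s)\geq 27/26,$$
contrary to (\ref{upper}).
We are left with the case
\begin{equation}\label{last}
c_{ij}=-1/2,\qquad\ip{a_i}{a_j}=-3/2\qquad(i\neq j).
\end{equation}

\subsection{The remaining case in type $E_7$}

We will construct a lattice point of $U$ which is too short.
The two roots of $D$ are orthogonal.
So by Lemma \ref{local}(a), for $\alpha\in D$ and $c\in X$ the number $p_\alpha(c)=|(\alpha,\rho c)|$ is the same for all $\rho$ adapted to $z$.
Call two points with $p_\alpha\neq 0$ equivalent if $(\alpha,\rho(\cdot))$ has the same sign on both, for every $\rho$ adapted to $z$.
The classes will be called {\it $\alpha$-legs}.
Note that $z+\epsilon c$ is equivalent to $c$.

Let $y$ be close to $z$ with $p_\alpha(y)\neq 0$, and let $\rho$ be adapted to $y$.
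If $(\alpha,\rho c)>0$, then $p_\alpha$ does not vanish on $[y,c]$, so $c$ is equivalent to $y$ by continuity.
Therefore:
\begin{equation}\label{legs}
(\alpha,\rho c)=p_\alpha(c)\mbox{ if $c$ is on the $\alpha$-leg of $y$,}\qquad(\alpha,\rho c)=-p_\alpha(c)\mbox{ otherwise.}
\end{equation}

Let $V_\alpha$ be a vector building of rank one with a ray for each $\alpha$-leg (and two spare rays).
Let $\ell_\alpha(c)\in V_\alpha$ be the point of norm $p_\alpha(c)/\sqrt2$ on the ray of $c$.
By (\ref{legs}), for $y$ close to $z$ we have
$$\ip cy=(\pi c,\pi y)+\sum_{\alpha\in D}\ip{\ell_\alpha c}{\ell_\alpha y},$$
and the same formula gives $\ip c{c'}_z$ for any $c,c'\in X$.
So $(\pi,\ell_{\alpha_d},\ell_{\alpha_7})$ embeds a small ball about $z$ isometrically in $M\times V_{\alpha_d}\times V_{\alpha_7}$.
Its projection to $V_{\alpha_d}\times V_{\alpha_7}$ is convex, and generates a cone in which the image of our relation is semistable.
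By Lemma \ref{proj} the associated function is non-positive on all of $V_{\alpha_d}\times V_{\alpha_7}$.
That is:

{\it - For each $\alpha\in D$, no $\alpha$-leg carries more than half of the total weight $\sum t_ip_\alpha(a_i)$.}

Call $\alpha\in D$ {\it branched} if $a_1,a_2,a_3$ lie on three different $\alpha$-legs.

\begin{lemma}\label{branched}
We have $t_1=t_2=t_3=1/3$, and at most one $\alpha\in D$ is branched.
If $\alpha$ is branched, then $\xi=\omega_6/2$ and $p_\alpha(a_i)=1$ for all $i$.
\end{lemma}

\begin{proof}
Put $h_i^\alpha=\sum_jt_j\ip{\ell_\alpha a_i}{\ell_\alpha a_j}$.
Computing $\sum_jt_jc_{ij}$ by (\ref{last}), we get
\begin{equation}\label{rows}
4t_i-\tfrac12=|\xi|^2+\textstyle\sum_{\alpha\in D}h_i^\alpha.
\end{equation}
If $\alpha$ is not branched, then the weight is either zero or shared equally between two legs.
So $h_i^\alpha=0$.
If neither root is branched, the lemma follows from (\ref{rows}).

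Suppose $\alpha$ is branched, and write $p_i=p_\alpha(a_i)$, a positive integer.
Then $h_i^\alpha=\frac12p_i(t_ip_i-t_jp_j-t_kp_k)$, where $\{i,j,k\}=\{1,2,3\}$.
Each bracket is non-positive, so
$$\textstyle\sum_ih_i^\alpha\leq-\frac12\sum_it_ip_i\leq-\frac12.$$
Summing (\ref{rows}) over $i$ gives $|\xi|^2\geq 1$.
By (\ref{upper}) equality holds throughout.
Hence $\xi=\omega_6/2$, all $p_i=1$, and the other root is not branched.
Now (\ref{rows}) reads $4t_i-\frac12=t_i+\frac12$.
\end{proof}

Choose $y$ on the segment from $z+\epsilon a_1$ to $z+\epsilon a_2$, close to but distinct from the first endpoint.
For each $\alpha\in D$, the point $y$ lies on the $\alpha$-leg of $a_1$ or of $a_2$, unless $p_\alpha$ vanishes at both (and hence at $a_3$).
Let $\rho$ be adapted to $y$.
By (\ref{legs}) and Lemma \ref{branched},
$$(\rho a_1,\rho a_2)=-\tfrac12,\qquad\rho a_1+\rho a_2+\rho a_3=\left\{\begin{array}{ll}-3\xi&\mbox{if no root is branched,}\\-3\xi-\alpha/2&\mbox{if $\alpha$ is branched.}\end{array}\right.$$

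Put $b=a_1+a_2$ and $\beta=\rho b-\rho a_1-\rho a_2$.
By (\ref{last}), $|b|^2=4$ and $(\rho b,\rho a_i)\geq\ip b{a_i}=2$ for $i=1,2$.
Since $|\rho a_1+\rho a_2|^2=6$, we obtain $|\beta|^2\leq 4+6-8=2$.
For $v\in\Lambda\cap\sigma$, the point $b+(a_3+y_v)$ is a lattice point of $U$.
So by (\ref{retr}) and Prop. \ref{face},
\begin{equation}\label{final}
7/2\leq|b+(a_3+y_v)|^2\leq|\beta+\rho a_1+\rho a_2+\rho a_3+v|^2.
\end{equation}

If no root is branched, then $3\xi\in\Lambda\cap\sigma$.
For $v=3\xi$ the right side of (\ref{final}) is $|\beta|^2\leq 2$, a contradiction.

Suppose that $\alpha$ is branched, and take $v=\omega_6=2\xi$.
The integer $(\rho b,\omega_6)=\ip b{y_v}$ is at least $-2$, because $|b+y_v|^2\geq 7/2$.
As $(\rho a_i,\omega_6)=-2$, it follows that $(\beta,\omega_6)\geq 2$.
In particular $\beta\neq-\alpha$, so $(\beta,\alpha)>-2$.
The right side of (\ref{final}) is therefore
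$$|\beta-\tfrac12\omega_6-\tfrac12\alpha|^2=|\beta|^2+\tfrac32-(\beta,\omega_6)-(\beta,\alpha)<\tfrac72.$$
This contradiction proves Thm. \ref{main}.\qed

\begin{rk}
The bound on the rank was used only in this last section.
In general, a counterexample to Conjecture \ref{conj} of least dimension has an irreducible Weyl group of rank at least 8, contains a face $\sigma$ of dimension at least 5, and has no unopposed point of small type.
In type $E_8$ the relation found in the proof of Thm. \ref{short} may involve up to five points of $F$, and Lemma \ref{ineq} does not extend to that situation.
\end{rk}

\begin{thebibliography}{99}

\bibitem{bl} A. Balser and A. Lytchak, Centers of convex subsets of buildings, {\it Ann. Global Anal. Geom.} 28 (2005), 201--209.

\bibitem{bl2} A. Balser and A. Lytchak, Building-like spaces, {\it J. Math. Kyoto Univ.} 46 (2006), 789--804.

\bibitem{bmr} M. Bate, B. Martin and G. R\"ohrle, The strong Centre Conjecture: an invariant theory approach, {\it J. Algebra} 372 (2012), 505--530.

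\bibitem{bb} M. Bestvina and N. Brady, Morse theory and finiteness properties of groups, {\it Invent. Math.} 129 (1997), 445--470.

\bibitem{bourbaki} N. Bourbaki, {\it Groupes et alg\`ebres de Lie, IV--VI}, Hermann, 1968.

\bibitem{bh} M. Bridson and A. Haefliger, {\it Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{hoffman} A. J. Hoffman, On approximate solutions of systems of linear inequalities, {\it J. Res. Nat. Bur. Standards} 49 (1952), 263--265.

\bibitem{klm} M. Kapovich, B. Leeb and J. Millson, Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity, {\it J. Differential Geom.} 81 (2009), 297--354.

\bibitem{kempf} G. Kempf, Instability in invariant theory, {\it Ann. of Math.} 108 (1978), 299--316.

\bibitem{kl} B. Kleiner and B. Leeb, Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings, {\it Publ. Math. IH\'ES} 86 (1997), 115--197.

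\bibitem{lrc} B. Leeb and C. Ramos-Cuevas, The center conjecture for spherical buildings of types $F_4$ and $E_6$, {\it Geom. Funct. Anal.} 21 (2011), 525--559.

\bibitem{mt} B. M\"uhlherr and J. Tits, The center conjecture for non-exceptional buildings, {\it J. Algebra} 300 (2006), 687--706.

\bibitem{mw} B. M\"uhlherr and R. Weiss, Receding polar regions of a spherical building and the center conjecture, {\it Ann. Inst. Fourier} 63 (2013), 479--513.

\bibitem{mum} D. Mumford, {\it Geometric invariant theory}, Springer, 1965.

\bibitem{rc} C. Ramos-Cuevas, The center conjecture for thick spherical buildings, {\it Geom. Dedicata} 166 (2013), 349--407.

\bibitem{rousseau} G. Rousseau, Immeubles sph\'eriques et th\'eorie des invariants, {\it C. R. Acad. Sci. Paris} 286 (1978), A247--A250.

\bibitem{scharlau} R. Scharlau, A structure theorem for weak buildings of spherical type, {\it Geom. Dedicata} 24 (1987), 77--84.

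\end{thebibliography}

\end{document}
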